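\documentclass[12pt,a4paper]{article}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{corol}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{claim}{Claim}

\def\Rr{\mathbf{R}}
\let\epsi\varepsilon
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dive}{div}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title{Uniqueness of Ricci flow on open 3-manifolds of nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete metric of nonnegative Ricci curvature on a $3$-manifold is the initial value of at most one complete Ricci flow. No upper curvature bound and no lower volume bound is assumed, on the initial metric or on the flows. The main step is a curvature estimate for collapsed regions whose dependence on the volume is almost optimal. It is obtained from the evolution of least area surfaces in the universal cover.
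\end{abstract}

\section{Introduction}

By a \emph{Ricci flow} on a manifold $M$ we mean a solution of $\partial_t g=-2\Ric$ which is smooth on $M\times[0,T]$. It is \emph{complete} if each $g(t)$ is complete. R.~Hamilton \cite{Ham1} proved that on a closed manifold the flow is determined by its initial metric. On an open manifold this remains true among complete flows of bounded curvature, by B.-L.~Chen and X.-P.~Zhu \cite{CZ}. For the linear heat equation, some growth condition of this kind cannot be avoided. The \emph{strong uniqueness problem} asks when, for Ricci flow, completeness alone is enough. On surfaces it always is, by P.~Topping \cite{Top}. In dimension $3$, Chen \cite{Che} showed that it is enough if the initial metric has bounded nonnegative sectional curvature.

The basic curvature condition for three-dimensional Ricci flow is $\Ric\ge0$. Existence of a complete flow under this sole assumption is the subject of a conjecture of Topping (see \cite{Lai,CM}). Here we solve the corresponding uniqueness problem.

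\begin{theo}\label{thm:main}
Let $g(\cdot)$ and $\tilde g(\cdot)$ be complete Ricci flows on a $3$-manifold, defined on $[0,T]$. If $g(0)=\tilde g(0)$ and this metric has nonnegative Ricci curvature, then $g(t)=\tilde g(t)$ for all $t\in[0,T]$.
\end{theo}

\begin{corol}
Along such a flow, every isometry of $g(0)$ is an isometry of each $g(t)$.
\end{corol}

The difficulty is that the manifold may collapse at infinity. The curvature can then be unbounded at every positive time, as in an example of E.~Cabezas-Rivas and B.~Wilking \cite{CW}. M.~Simon and Topping \cite{ST1} bound it by $C(v)/t$ where balls have volume ratio at least $v$, but their function $C(v)$ comes from a compactness argument. We need to know how it grows as $v\to0$.

\begin{theo}\label{thm:curv}
For every $\epsi>0$ there is $C_\epsi$ with the following property. Let $g(\cdot)$ be a complete Ricci flow with $\Ric\ge0$ on $\Rr^3$, defined on $[0,T]$. Suppose that $\vol B_t(x,r)\ge vr^3$ for all $t\in[0,T]$, and that $T\le vr^2$. Then
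$$|\Rm|(x,T)\le \frac{C_\epsi}{v^{1+\epsi}\,T}.$$
\end{theo}

The exponent cannot be less than $1$. Indeed, the expanding soliton coming out of a $2$-dimensional cone of angle $2\pi v$ has curvature $(v^{-1}-1)/2t$ at its tip, and one can take its product with $\Rr$.

L.~Bessi\`eres, G.~Besson and S.~Maillot \cite{BBM} study another class of open $3$-manifolds which collapse at infinity, those with cusp-like ends. They pass to the universal cover. They control the thin part through the evolution of least area discs and annuli, after Hamilton \cite{Ham2} and R.~Bamler. They also propagate closeness of two flows on regions which shrink with time. We follow them in using the evolution of area, here for closed least area surfaces which enclose a collapsed ball. By the Gauss--Bonnet formula, such a surface loses area at rate almost $8\pi$ if it is a sphere, and almost no area otherwise. Either alternative forces a much larger collapsed ball at an earlier time, and this leads to Theorem~\ref{thm:curv}.

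We now compare Theorem~\ref{thm:main} with earlier results. B.~Kotschwar \cite{Kot} introduced an energy method, which we use below, and allowed some growth of the curvature. M.-C.~Lee \cite{Lee} proved uniqueness among complete flows with $|\Rm|\le C/t$, and deduced strong uniqueness for uniformly noncollapsed, nonnegatively curved $3$-manifolds. Combined with \cite{CXZ,ST1}, his theorem gives the case of Theorem~\ref{thm:main} in which the volumes of unit balls are bounded below. S.~Huang and Z.~Peng \cite{HP1,HP2} have recently extended pseudolocality to arbitrary complete flows, with applications to strong uniqueness. Pseudolocality requires local noncollapsing, so it gives no uniform time interval in our setting. Flows from collapsed data of unbounded curvature were constructed in \cite{CW} for nonnegative sectional curvature, and by Y.~Lai \cite{Lai}, without a completeness statement, for $\Ric\ge0$. A.~Chau and A.~Martens \cite{CM} studied the latter flows when the volume ratio decays at a rate defined through the unspecified function $C(v)$.

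Section~\ref{sec:areas} contains the facts on least area surfaces which do not involve the flow. Theorem~\ref{thm:curv} is proved in Section~\ref{sec:curv}. For manifolds of almost linear volume growth the loss $v^{-\epsi}$ has to be compensated, and in Section~\ref{sec:slow} we show that their end is narrow enough for this. Section~\ref{sec:persist} gives uniqueness under a subquadratic curvature bound, and Section~\ref{sec:proof} concludes.

All manifolds are connected. The letters $C,c$ denote positive universal constants, and $C',c'$ denote constants which may also depend on the metrics under consideration. A subscript $t$ refers to the metric $g(t)$.

\section{Enclosing areas}\label{sec:areas}

In this section $(M,g)$ is a complete noncompact $3$-manifold with $\Ric\ge0$. We write $N_s(K)$ for the open $s$-neighbourhood of $K$, and $\Per$ for the perimeter. The mean curvature $H$ of a boundary is the trace of its second fundamental form $\II$ for the outward normal $\nu$.

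\subsection{Definition and first properties}

\begin{defi}
The \emph{enclosing area} $\cala(K)$ of a bounded set $K$ is the infimum of $\Per E$ over all bounded sets $E\supset K$. We put $\alpha(x,r):=\cala(B(x,r))$.
\end{defi}

Clearly $\cala$ is monotone under inclusion. The first part of the next lemma is a form of the Calabi--Yau estimate \cite{Yau}.

\begin{lem}\label{lem:yau}
Let $E$ be a bounded set of finite perimeter.
\begin{enumerate}[(i)]
\item For every ball, $\vol(E\cap B(x,r))\le2r\Per E$.
\item If $y\in\bar E$, and $\partial E\cap B(y,2r)$ is smooth with $|H|\le1/r$, then $\alpha(y,r)\le15\Per E$.
\end{enumerate}
Moreover, for $r\le r'$,
\begin{equation}\label{eq:alpha}
\frac{\vol B(x,r)}{2r}\le\alpha(x,r)\le\frac{3\vol B(x,r)}{r},\qquad \alpha(x,r')\le6\Big(\frac{r'}r\Big)^2\alpha(x,r).
\end{equation}
\end{lem}

\begin{proof}
Let $b$ be the Busemann function of a ray, so that $\Delta b\ge0$ and $|\nabla b|=1$. Let $f$ be $b-b(x)+r$, truncated to take values in $[0,2r]$. The divergence of $f\nabla b$ is nonnegative, and is at least $1$ on $B(x,r)$. Integrating over $E$ gives (i). With the Bishop--Gromov inequality this yields \eqref{eq:alpha}.

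In (ii), each point of $B(y,r)\setminus E$ lies on a minimising normal geodesic of length less than $r$ issued from $\partial E\cap B(y,2r)$. By the Heintze--Karcher inequality, these points fill a volume of at most $\frac94r\Per E$. Thus $\vol B(y,r)\le5r\Per E$.
\end{proof}

\begin{lem}\label{lem:reg}
Let $K$ be compact, $s>0$ and $\lambda\ge0$. If a bounded set $E$ locally minimises $\Per-\lambda\vol$ among sets containing $N_s(K)$, then $\partial E$ is a $C^{1,1}$ surface with $H\ge\lambda$. Away from $\overline{N_s(K)}$ it is smooth, with $H=\lambda$.
\end{lem}

\begin{proof}
This is classical for smooth obstacles (see \cite[Section 1]{HI}). We recall why an interior ball condition suffices. The obstacle $N=N_s(K)$ is a countable union of balls of one small radius. For some $C'$, each such ball $B$ satisfies $\Per(F\cup B)\le\Per F+C'\vol(B\setminus F)$ for all $F$. Adding the balls one at a time gives the same inequality for $N$. Hence $E$ is an unconstrained almost minimiser, and $\partial E$ is a $C^{1,\beta}$ surface of bounded mean curvature \cite{Tam}.

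At a contact point, $\partial E$ is touched from inside by a ball of fixed radius. The Harnack inequality then shows that it separates at most quadratically from its tangent plane. Interior estimates off the contact set give the $C^{1,1}$ bound, as in \cite{Caf}. The assertions on $H$ follow from the first variation.
\end{proof}

\subsection{A Minkowski inequality}

The next result is a local relative of the Minkowski inequality for outward minimising sets, which is proved in \cite{BFM} under Euclidean volume growth. Its constant does not deteriorate under collapse.

\begin{prop}\label{prop:mink}
There is $C_1\ge1$ with the following property. Let $K$ be compact and nonempty, let $0<\sigma\le\ell$, and put $A_j:=\cala(N_{j\sigma}(K))$ for $j=1,2$. If $\alpha(z,\ell)\ge C_1A_2$ for all $z\in N_{10\ell}(K)$, then
$$A_2-A_1\ge\frac{\sigma}{C_1\ell}\,A_1.$$
\end{prop}

\begin{proof}
Let $\calc$ be the class of sets $E\subset N_{9\ell}(K)$ with $\Per E\le6A_2$. If $C_1$ is large, Lemma~\ref{lem:yau}(i) shows that such a set fills at most half of any $\ell$-ball centred in $N_{10\ell}(K)$. We sum the relative isoperimetric inequality \cite{Bus} over a covering by such balls of bounded multiplicity, and get $\vol E\le C_0\ell\Per E$ with $C_0\ge1$ universal. Put $\lambda_0:=(2C_0\ell)^{-1}$ and $J_\lambda:=\Per-\lambda\vol$. Then $J_\lambda\ge\frac12\Per$ on $\calc$ for $0\le\lambda\le\lambda_0$. Let $\Psi_j(\lambda)$ be the minimum of $J_\lambda$ among the sets of $\calc$ containing $N_{j\sigma}(K)$.

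We first check that $\Psi_j(0)=A_j$. Given a competitor for $A_j$ of perimeter at most $2A_2$, minimise the perimeter inside a very large ball containing it. By Lemma~\ref{lem:yau}(ii), the closure of the minimiser has no point at distance $5\ell$ from $K$. Its part inside $N_{5\ell}(K)$ belongs to $\calc$, which proves the equality.

It follows that every minimiser for $\Psi_j(\lambda)$ has perimeter at most $2A_2$, so the perimeter constraint is inactive. Again it has no point at distance $5\ell$ from $K$. It has no part further away, since that part would contribute positively to $J_\lambda$. Thus Lemma~\ref{lem:reg} applies to it.

The functions $\Psi_j$ are concave and Lipschitz. Fix $\lambda$ where both are differentiable. Then every minimiser for $\Psi_j(\lambda)$ has volume $-\Psi_j'(\lambda)$. Let $F$ and $E$ be minimisers for $j=1$ and $j=2$. Since $E\cup F\in\calc$ and
$$J_\lambda(E\cap F)+J_\lambda(E\cup F)\le J_\lambda(E)+J_\lambda(F),$$
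we may replace $F$ by $E\cap F$. Let $w$ be the signed distance to $\partial E$, positive in $E$. Since $H\ge\lambda$ and $\Ric\ge0$, we have $\Delta w\le-\lambda$ in $E$. The divergence theorem on $F\cap\{w<s\}$ gives, for almost every $s>0$,
$$\Per(F\cap\{w>s\})\le\Per F-\lambda\vol(F\cap\{w<s\}).$$
For $s<\sigma$ the set $\{w>s\}$ contains $N_\sigma(K)$. Therefore $F\cap\{w>s\}$ is again a minimiser, and has the same volume as $F$. By the coarea formula,
$$\Psi_1'(\lambda)-\Psi_2'(\lambda)=\vol E-\vol F\ge\int_0^\sigma\Per\{w>s\}\,ds\ge\sigma A_1.$$
Integrating in $\lambda$, we obtain $0\le\Psi_2(\lambda_0)-\Psi_1(\lambda_0)\le A_2-A_1-\lambda_0\sigma A_1$. It remains to take $C_1\ge2C_0$.
\end{proof}

\section{A curvature estimate on the thin part}\label{sec:curv}

In this section $M$ is diffeomorphic to $\Rr^3$, and $g(\cdot)$ is a complete Ricci flow with $\Ric\ge0$ on a compact time interval $I$. In particular $g(t)$ is nonincreasing in $t$. We fix $A_*>0$ such that, for some $x_*$ and $r_*$,
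\begin{equation}\label{eq:Astar}
\alpha_t(x_*,r_*)\ge A_*\quad\text{for all }t\in I,
\end{equation}
and we put $c_0:=10^{-4}$. A closed embedded surface \emph{encloses} $K$ if it bounds a compact region containing $K$. We use the Gauss equation of a surface $\Sigma$ in the form
\begin{equation}\label{eq:gauss}
0\le R-\Ric(\nu,\nu)=2K_\Sigma+\Ric(\nu,\nu)+|\II|^2-H^2.
\end{equation}
The quantity $R-\Ric(\nu,\nu)$ is the rate at which the flow decreases the area element of $\Sigma$.

\subsection{Evolution of least areas}

Let $K$ be compact and connected. For $s>0$ and $t\in I$ put
$$O(s,t):=\cala_t(N^t_s(K)),$$
where the neighbourhood is taken for $g(t)$. This function is nondecreasing in $s$. We compare it with barriers, as is done for the isoperimetric profile of a surface in \cite{AB}.

\begin{lem}\label{lem:hull}
The function $\min\{O,c_0A_*\}$ is lower semicontinuous. Suppose that $O(s_0,t_0)<c_0A_*$. Then this value is the area of a connected $C^{1,1}$ surface $\Sigma$ enclosing $K$. Moreover there is a function $\bar O\ge O$, defined for $s$ near $s_0$ and $t\le t_0$, such that at $(s_0,t_0)$
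\begin{equation}\label{eq:pde}
\bar O=O,\qquad\partial_t\bar O\le0,\qquad\partial_s^2\bar O=4\pi\chi(\Sigma)+\partial_t\bar O.
\end{equation}
\end{lem}

\begin{proof}
Let $s$ range in a bounded interval. Choose $\rho\ge r_*$ such that $N_s^t(K)\subset B_t(x_*,\rho)$ for all such $s$ and all $t$. If $d_t(x_*,y)=4\rho$, then $\alpha_t(y,\rho)\ge A_*/150$ by \eqref{eq:alpha}. As in the previous proof, Lemma~\ref{lem:yau}(ii) shows that a competitor of perimeter less than $2c_0A_*$ can be replaced by one inside $B_t(x_*,4\rho)$ with no larger perimeter. These balls lie in a fixed compact set. This gives the semicontinuity, and the existence of a minimiser $E$ at $(s_0,t_0)$.

By minimality, $E$ is connected and its complement has no bounded component. Since $M$ is simply connected and has one end, $\Sigma:=\partial E$ is connected. It is $C^{1,1}$ by Lemma~\ref{lem:reg}. Let $\Sigma_\delta$ be its parallel surface at signed $g(t_0)$-distance $\delta$, and put $\bar O(s,t):=\area_t\Sigma_{s-s_0}$. The surface $\Sigma_{s-s_0}$ encloses $N_s^{t_0}(K)$, which contains $N^t_s(K)$ for $t\le t_0$. Hence $\bar O\ge O$. At $(s_0,t_0)$,
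$$\partial_t\bar O=-\int_\Sigma(R-\Ric(\nu,\nu)),\qquad\partial_s^2\bar O=\int_\Sigma(H^2-|\II|^2-\Ric(\nu,\nu)).$$
Now \eqref{eq:pde} follows from \eqref{eq:gauss} and the Gauss--Bonnet formula, which extends to $C^{1,1}$ surfaces by approximation.
\end{proof}

\begin{lem}\label{lem:compare}
Let $s,\sigma>0$, let $t_0<t_1$ be in $I$, and let $0<L\le c_0A_*$. If $O(s,t_0)\ge L$, then
$$O(s+\sigma,t_1)\ge L-\Big(8\pi+\frac{11L}{\sigma^2}\Big)(t_1-t_0).$$
If no sphere of area less than $L$ encloses $K$ at a time in $[t_0,t_1]$, then the term $8\pi$ can be omitted.
\end{lem}

\begin{proof}
Choose a smooth function $\phi:[s,s+2\sigma]\to[0,L]$ with $\phi(s)=0$, $\phi=L$ on $[s+\sigma,s+2\sigma]$, and $|\phi''|\le10L/\sigma^2$. For $\delta>0$ put
$$\psi:=\phi-(8\pi+11L/\sigma^2)(t-t_0)-\delta.$$
We have $O>\psi$ at time $t_0$. Suppose that this fails later. Consider the first time at which it does, and a minimum point of $O-\psi$ at that time. This point is not $s$, and by monotonicity of $O$ we may take it in $(s,s+\sigma]$. There $O<L$, $\partial_s^2\bar O\ge\phi''$ and $\partial_t\bar O\le\partial_t\psi$. Since $\chi(\Sigma)\le2$, equation \eqref{eq:pde} gives $\phi''\le-11L/\sigma^2$, a contradiction. We then let $\delta\to0$. For the last assertion, use $\chi(\Sigma)\le0$ instead.
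\end{proof}

For spheres there is an opposite inequality, with the same constant $8\pi$. It is Hamilton's argument \cite{Ham2} for a conformal metric.

\begin{lem}\label{lem:sphere}
Let $T-\tau,T\in I$ with $\tau>0$. Every $C^1$ sphere $\Sigma$ which encloses $\bar B_T(x,\sigma)$ satisfies
$$\area_{T-\tau}\Sigma\ge8\pi\tau-64\pi\tau^2/\sigma^2.$$
\end{lem}

\begin{proof}
Let $W$ be a large compact smooth domain from which a tiny ball around $x$ has been removed. There is a smooth defining function $\varrho:W\to[0,1]$ for $\partial W$ with $\varrho=1$ on $\Sigma$ and $|\nabla\varrho|_T\le2/\sigma$. The gradient bound then holds for all $t\le T$. For small $\delta$, the domain $\{\varrho\ge\delta\}$ has strictly convex boundary for all the metrics $\varrho^{-2}g(t)$ with $t\in[T-\tau,T]$. The sphere $\Sigma$ is homologically nontrivial in this domain.

Let $S(t)$ be the least $\varrho^{-2}g(t)$-area of a homotopically nontrivial sphere in $\{\varrho\ge\delta\}$. This is a Lipschitz function of $t$. By Meeks and Yau \cite{MY}, it is realised by a branched minimal immersion. With respect to $g(t)$, the mean curvature of this immersion satisfies $H^2=4(\partial_\nu\varrho)^2/\varrho^2\le16/(\sigma\varrho)^2$. Branch points only increase $\int K_\Sigma$, so this integral is at least $4\pi$. We use the immersion as a competitor at later times. Since $\varrho\le1$, \eqref{eq:gauss} gives for almost every $t$
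$$S'\le-\int\varrho^{-2}(R-\Ric(\nu,\nu))\le-8\pi+\int H^2\le-8\pi+\frac{16}{\sigma^2}S.$$
As $S(T)\ge0$, we conclude that $\area_{T-\tau}\Sigma\ge S(T-\tau)\ge\frac{\pi\sigma^2}2(1-e^{-16\tau/\sigma^2})$.
\end{proof}

\subsection{Collapse propagates backwards}

\begin{prop}\label{prop:step}
For every $\epsi\in(0,1)$ there are $\Lambda_*\ge2$ and $v_0\in(0,1)$ with the following property. Suppose that
$$\alpha_T(x,r)\le a,\qquad a\le v_0r^2,\qquad\Lambda_*a\le A_*,\qquad[T-\Lambda_*a,T]\subset I.$$
Then there are $\Lambda\in[2,\Lambda_*]$, a time $t\in[T-\Lambda_*a,T]$ and a point $z$ such that
$$d_T(x,z)\le11\Lambda r\quad\text{and}\quad\alpha_t(z,\Lambda r)\le\Lambda^{1+\epsi}a.$$
\end{prop}

\begin{proof}
The idea is to go back in time by a large multiple of $a$. If the enclosing areas of nearby neighbourhoods have all grown at rate $8\pi$, then they are large but their differences are small, and the Minkowski inequality applies. If not, spheres are too large to be minimisers, and $O$ is concave in $s$.

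Put $\sigma:=r/5$ and $K:=\bar B_T(x,\sigma)$, so that $O(4\sigma,T)\le a$. Choose $\Lambda_1\ge10C_1$ and then $\Lambda_2\ge10$ such that
$$(\Lambda_1/5C_1)^\epsi\ge150C_1^2,\qquad(\Lambda_2/5)^\epsi\ge40\pi\Lambda_1.$$
Put $\tau_1:=\Lambda_1a$, $\tau_2:=3\Lambda_2\tau_1$ and $t_j:=T-\tau_j$. We take $\Lambda_*:=90\Lambda_1\Lambda_2/c_0$, so that all the areas below are less than $c_0A_*$. We take $v_0$ so small that $400\tau_2^2/\sigma^2\le a/10$. Then in each application of Lemmas~\ref{lem:compare} and~\ref{lem:sphere}, the term containing $\sigma^{-2}$ contributes at most $a/10$. In particular, Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:upper}
O(3\sigma,t_1)\le8\pi\tau_1+2a.
\end{equation}

\paragraph{Case 1} $O(2\sigma,t_1)\ge8\pi\tau_1-a$.

We apply Proposition~\ref{prop:mink} at time $t_1$ to the closure $K'$ of $N^{t_1}_\sigma(K)$, with $\ell:=\Lambda_1\sigma/C_1$. By \eqref{eq:upper} we have $A_2-A_1\le3a$, whereas $\sigma A_1/(C_1\ell)\ge(8\pi-1)a$. So the hypothesis of that proposition fails. Hence some $z\in N^{t_1}_{10\ell}(K')$ satisfies
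$$\alpha_{t_1}(z,\ell)<C_1A_2\le30C_1\Lambda_1a.$$
For $\Lambda:=\ell/r=\Lambda_1/5C_1$, the right-hand side is $150C_1^2\Lambda a\le\Lambda^{1+\epsi}a$. Finally $d_T(x,z)\le2\sigma+10\ell\le11\Lambda r$.

\paragraph{Case 2} $O(2\sigma,t_1)<8\pi\tau_1-a$.

Put $L:=8\pi\tau_1-a/2$. By Lemma~\ref{lem:sphere}, every sphere enclosing $K$ has area greater than $L$ at time $t_1$, hence at all earlier times. The last assertion of Lemma~\ref{lem:compare} therefore implies $O(\sigma,t_2)<L$.

At time $t_2$, such spheres have area at least $4\pi\tau_2$. By Lemma~\ref{lem:hull}, the set of $s$ with $O(s,t_2)<4\pi\tau_2$ is an open interval $(0,s_*)$ on which $O(\cdot,t_2)$ is continuous. At each point of this interval it has an upper barrier with nonpositive second derivative, because $\chi(\Sigma)\le0$. So it is concave there. Being nonnegative, it satisfies $O(s,t_2)\le Ls/\sigma$ for $\sigma\le s<s_*$. If $s_*$ is finite, lower semicontinuity gives $4\pi\tau_2\le Ls_*/\sigma$. In any case $s_*>\Lambda_2\sigma$, and
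$$\alpha_{t_2}(x,\Lambda_2\sigma)\le O(\Lambda_2\sigma,t_2)\le8\pi\Lambda_1\Lambda_2a.$$
We take $z:=x$ and $\Lambda:=\Lambda_2/5$. The right-hand side is $40\pi\Lambda_1\Lambda a\le\Lambda^{1+\epsi}a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:curv}}

We need the following consequence of the local lemma of Simon and Topping \cite[Lemma 4.1]{ST1}. For each $w>0$ there are $\hat T,\hat C>0$ such that, in a complete $3$-dimensional Ricci flow with $\Ric\ge0$ on $[t,t+\hat Tr^2]$,
\begin{equation}\label{eq:ST}
\vol B_t(y,r)\ge wr^3\quad\Longrightarrow\quad|\Rm|(y,t+\hat Tr^2)\le\hat Cr^{-2}.
\end{equation}
We only use it for $w=v_0/3$.

We may assume that $\epsi<1$ and $r=1$. Then $v\le4\pi/3$, and \eqref{eq:Astar} holds with $A_*=v/2$. By volume comparison,
\begin{equation}\label{eq:BG}
\alpha_t(z,s)\ge vs^2/16\quad\text{for }z\in B_t(x,1)\text{ and }s\le1.
\end{equation}
Put $P:=Bv^{-(1+\epsi)/(1-\epsi)}$, where $B$ is large depending only on $\epsi$. In particular $P\ge1$. We shall show that on the compact set $\{(y,t):d_t(x,y)\le1\}$, the function
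$$|\Rm|(y,t)\cdot\min\Big\{\frac tP,\frac{(1-d_t(x,y))^2}{P^2}\Big\}$$
is less than a universal constant $C_2$. Since $T\le v$, this gives
$$T|\Rm|(x,T)\le C_2\max\{P,vP^2\}\le C_\epsi v^{-(1+3\epsi)/(1-\epsi)},$$
which proves the theorem because $\epsi$ is arbitrary.

Suppose that the maximum is at least $C_2$ and is attained at $(y,\bar t)$. Put $Q:=|\Rm|(y,\bar t)$, $\gamma:=1-d_{\bar t}(x,y)$ and $\tau:=P/Q$. Then $\tau\le\bar t/C_2$ and $P/\sqrt Q\le\gamma/\sqrt{C_2}$. Moreover $|\Rm|\le4Q$ wherever $\bar t/2\le t\le\bar t$ and $d_t(x,\cdot)\le1-\gamma/2$. By \cite[Lemma 8.3(b)]{Per}, at these times $-\partial_td_t(x,z)\le C\sqrt Q$ as long as $d_t(x,z)\le1-3\gamma/4$. So if $C_2$ is large,
\begin{equation}\label{eq:stay}
B_{\bar t}(y,\gamma/8)\subset B_t(x,1)\quad\text{for all }t\in[\bar t-\tau,\bar t].
\end{equation}

Put $z_0:=y$, $r_0:=(2\hat C/Q)^{1/2}$ and $t_0:=\bar t-\hat Tr_0^2$. For large $B$ we have $t_0\ge\bar t-\tau/2$. By \eqref{eq:ST} and \eqref{eq:alpha}, $\alpha_{t_0}(z_0,r_0)\le v_0r_0^2$. We now iterate Proposition~\ref{prop:step}. This produces points $z_k$, nonincreasing times $t_k$, and radii $r_k$ with $2\le r_{k+1}/r_k\le\Lambda_*$, such that
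$$\alpha_{t_k}(z_k,r_k)\le a_k:=v_0r_0^2\,(r_k/r_0)^{1+\epsi}\le v_0r_k^2.$$
We stop at the first index $n$ for which $a_n<vr_n^2/16$. For $k\le n$ we have $r_k/r_0\le C_\epsi v^{-1/(1-\epsi)}$. Hence
$$a_k\le\frac{C_\epsi}B\,\tau,\qquad r_k\le\frac{C_\epsi}B\,\gamma,$$
with $C_\epsi$ independent of $B$. Recall that $\tau\le v$, and note that $a_k$ and $r_k$ grow geometrically. So for large $B$ we have $\Lambda_*a_k\le A_*$, and the total time used is at most $\tau/2$. This justifies every step of the iteration. Also $r_n\le1$ and $d_{\bar t}(y,z_n)\le22r_n<\gamma/8$. By \eqref{eq:stay}, the inequality $\alpha_{t_n}(z_n,r_n)<vr_n^2/16$ contradicts \eqref{eq:BG}.\qed

\section{Ends of slow volume growth}\label{sec:slow}

In this section $(M,g)$ is complete, has $\Ric\ge0$, and is diffeomorphic to $\Rr^3$. We fix $x_0\in M$, and write $d(y):=d(x_0,y)$ and $\alpha(s):=\alpha(x_0,s)$. C.~Sormani \cite{Sor} proved that linear volume growth implies sublinear diameter growth. We need to gain a power, under a weaker hypothesis.

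\begin{prop}\label{prop:slow}
There is a universal $\eta\in(0,1)$ such that, if $\alpha(s)\le s^\eta$ for all large $s$, then
$$\alpha\big(z,C'\sqrt{1+d(z)}\big)\ge\alpha(1)\quad\text{for all }z\in M.$$
\end{prop}

We shall show that the level sets of a proper harmonic function have small diameter. The idea of controlling small balls along a gradient flow by an integral of the Hessian comes from \cite{CN,KW}. Since $M$ is simply connected, it is unicoherent: two closed connected sets which cover $M$ have connected intersection.

\begin{proof}
Let $\beta>0$ be a small universal number, to be fixed at the end. We shall choose $\eta\le\beta$ in terms of $\beta$. The volume growth is less than quadratic, so $M$ is parabolic \cite{CY}. Hence it has an Evans potential \cite{Nak,HN}. This is a proper continuous function $u:M\to[0,\infty)$ which vanishes on a small smooth closed ball around $x_0$, and is positive and harmonic outside. We normalise its flux to be $1$, so that
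\begin{equation}\label{eq:flux}
\int_{\{a<u<b\}}|\nabla u|^2=b-a\qquad(0\le a<b).
\end{equation}

We first show that
\begin{equation}\label{eq:grad}
|\nabla u|(y)\le C/\alpha(d(y))\quad\text{if }d(y)\ge4.
\end{equation}
Put $\rho:=d(y)/2$, and let $y'$ maximise $(\rho-d(y,\cdot))^2|\nabla u|$ on $B(y,\rho)$. Put $q:=|\nabla u|(y')$ and $\ell:=(\rho-d(y,y'))/2$. On $B(y',\ell)$ we have $|\nabla u|\le4q$, so the oscillation of $u$ is at most $8q\ell$. The mean value inequality \cite{LS} for the subharmonic function $|\nabla u|^2$ and \eqref{eq:flux} give $q^2\le Cq\ell/\vol B(y',\ell)$. By volume comparison, $\rho^2|\nabla u|(y)\le4\ell^2q\le C\rho^3/\vol B(y,\rho)$, which proves \eqref{eq:grad}. In particular $u\le C'd$.

\begin{claim}\label{claim:hess}
If $\eta$ is small enough, then $\int_{\{100\le d\le D\}}|\nabla^2u|\le\beta^2\log D+C'$ for all $D\ge100$.
\end{claim}

Cover $\{d\ge100\}$ by balls $B=B(y,d(y)/10)$, with a bounded number of centres in each dyadic annulus. Put $I_B:=\int_B|\nabla^2u|$. Bochner's formula with a cutoff gives $I_B\le C\alpha(d(y))\sup_{2B}|\nabla u|$. Thus $I_B\le C$. By the Cheng--Yau gradient estimate \cite{CY}, we also have
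\begin{equation}\label{eq:IB}
I_B\le C\,\frac{\alpha(d(y))}{d(y)}\,(u(y)-b)\quad\text{whenever }u\ge b\text{ on }4B.
\end{equation}

Fix a large $\Lambda$ and consider the \emph{blocks} $[s,\Lambda s]$, where $s=\Lambda^j$ and $j\ge1$. We call a block \emph{good} if $\alpha(2\Lambda s)\le2\alpha(s/2)$. Take a good block and write $a:=\alpha(s)$. If $U$ is a component of $\{d>s/2\}$, then $\partial U$ is connected by unicoherence. It is covered by boundedly many balls of radius $s/10$, so the oscillation of $u$ on it is at most $Cs/a$. Define $\bar u:=u-\min_{\partial U}u$ on each $U$. The minimum principle and \eqref{eq:grad} give $0\le\bar u\le Cd/a$.

Let $\zeta$ be a Cheeger--Colding cutoff function \cite{CC1} which equals $1$ on $\{0.9s\le d\le1.1\Lambda s\}$, has support in $\{0.6s<d<2\Lambda s\}$, and satisfies $d|\nabla\zeta|+d^2|\Delta\zeta|\le C$. The function $\Delta(\zeta\bar u)$ vanishes outside the two transition annuli. Therefore
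$$\int\zeta\bar u\,|\nabla^2u|^2\le\frac12\int|\nabla u|^2\Delta(\zeta\bar u)\le Ca^{-2}.$$
For a ball $B$ centred in the block, Cauchy--Schwarz gives $I_B^2\le Ca\,d(y)\int_B|\nabla^2u|^2$. Multiplying by \eqref{eq:IB} and using the Harnack inequality for $\bar u$, we get $I_B^3\le Ca^2\int_B\bar u|\nabla^2u|^2$. Hence $\sum I_B^3\le C$. By H\"older's inequality, $\sum I_B\le C(\log\Lambda)^{2/3}$ over a good block.

Over any block, $\sum I_B\le C\log\Lambda$. Since $\alpha$ is monotone, at most $C\eta\log D+C'$ of the blocks below $D$ are not good. So the integral is at most
$$C\big((\log\Lambda)^{-1/3}+\eta\log\Lambda\big)\log D+C'.$$
Choosing first $\Lambda$ and then $\eta$ proves Claim~\ref{claim:hess}.

\begin{claim}\label{claim:point}
For every large real number $k$, the slab $S_k:=\{k\le u\le k+1\}$ contains a point $y$ with $\vol B(y,1)\ge k^{-\beta}$ and $|\nabla u|(y)\ge k^{-\beta}$.
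\end{claim}

Fix $k_0$ such that $d\ge200$ on $\{u\ge k_0\}$. Let $Z_k$ be the $5$-neighbourhood of $\{k_0\le u\le k+1\}$. Suppose that a ball $B$ of our covering meets $Z_k$ and has its centre at distance $d\ge k^2$. Then $I_B\le Ckd^{\eta-1}$, by \eqref{eq:IB} and the Harnack inequality. These terms have a bounded sum, so Claim~\ref{claim:hess} gives $\int_{Z_k}|\nabla^2u|\le C\beta^2\log k+C'$.

The function $m(x):=\int(1-d(x,y))_+\,dy$ is comparable to $\vol B(x,1)$. Since $u$ is harmonic, $\int_{B(x,1)}\langle\nabla u(y),\nabla_yd(x,y)\rangle\,dy=0$. Hence for almost every $x\in\{u\ge k_0\}$,
\begin{align*}
|\langle\nabla u,\nabla m\rangle|(x)&=\Big|\int_{B(x,1)}\big(\langle\nabla u(x),\nabla_xd(x,y)\rangle+\langle\nabla u(y),\nabla_yd(x,y)\rangle\big)\,dy\Big|\\
&\le\int_{B(x,1)}\int_{\gamma_{xy}}|\nabla^2u|\,dy,
\end{align*}
where $\gamma_{xy}$ is the minimising geodesic. Put $G:=\log(m|\nabla u|)$. We apply the segment inequality \cite{CC1} on unit balls, and use $|\langle\nabla u,\nabla\log|\nabla u|\rangle|\le|\nabla^2u|$. This gives
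$$\int_{\{k_0\le u\le k+1\}}|\langle\nabla u,\nabla G\rangle|\le C\int_{Z_k}|\nabla^2u|.$$
Let $\psi$ be the piecewise linear function which rises from $0$ to $1$ on $[k_0,k_0+1]$ and returns to $0$ on $[k,k+1]$. Testing $\Delta u=0$ against $\psi(u)G$, we obtain
$$\int_{S_k}G|\nabla u|^2=\int_{S_{k_0}}G|\nabla u|^2+\int\psi(u)\langle\nabla u,\nabla G\rangle\ge-C\beta^2\log k-C'.$$
To justify this at critical points, replace $|\nabla u|$ in $G$ by $(|\nabla u|^2+\delta)^{1/2}$ and let $\delta\to0$. By \eqref{eq:flux}, the left-hand side is an average of $G$. Both $m$ and $|\nabla u|$ are bounded above, so Claim~\ref{claim:point} follows if $\beta$ is small.

\begin{claim}\label{claim:diam}
For large $k$ and $y$ as in Claim~\ref{claim:point}, we have $S_k\subset B(y,\sqrt k)$.
\end{claim}

Suppose that this fails for a sequence $k\to\infty$. The sets $\{u\le k+1\}$ and $\{u\ge k\}$ are connected, by the maximum principle and because $M$ has one end. So $S_k$ is connected, and for each $s\le\sqrt k$ it has a point at distance $s/2$ from $y$. We deduce that, for large $k$ in the sequence,
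\begin{equation}\label{eq:reverse}
\vol B(y,s)\ge4.01\vol B(y,s/4)\quad\text{for all }s\in[k^{1/4},k^{1/2}].
\end{equation}

Indeed, take any such $s=s_k$, and let $\lambda^2$ be the average of $|\nabla u|^2$ on $B(y,s)$. The mean value inequality gives $\lambda\ge ck^{-\beta}$. By \eqref{eq:alpha} and the monotonicity of $\alpha(y,\cdot)$, we have $\vol B(y,s)\ge sk^{-\beta}/6$. Since $d(y)\ge c'k$, Bochner's formula and \eqref{eq:grad} give $\int_{B(y,d(y)/10)}|\nabla^2u|^2\le C'/k$. Now rescale distances by $1/s$, and consider the harmonic functions $(u-u(y))/(\lambda s)$. Their squared gradients have average $1$ on the unit ball. Their squared Hessians have average at most $C'k^{-1/2+3\beta}\to0$ on any fixed larger ball.

By Cheeger and Colding \cite{CC1,CC2}, a subsequence of the rescaled pointed spaces, with normalised measures, converges to a metric measure product $(\Rr\times Y,o,\mathfrak m)$. The functions converge to the first coordinate. As $\lambda s\to\infty$, the points of $S_k$ yield a point $p\in\{0\}\times Y$ with $d(o,p)=1/2$. The part of $B(o,1)$ lying over the $\frac14$-ball of $Y$ has measure at least $4\mathfrak m(B(o,\frac14))$. The remaining part contains $B(p,\frac14)$, whose measure is at least $\mathfrak m(B(o,\frac14))/27$. This proves \eqref{eq:reverse}.

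Put $\kappa:=\log_4(4.01)-1>0$. Iterating \eqref{eq:reverse} gives $\alpha(y,\sqrt k)\ge ck^{\kappa/4-\beta}$. On the other hand $k^{-\beta}\le|\nabla u|(y)\le Ck/d(y)$, so $d(y)\le k^2$. Therefore $\alpha(y,\sqrt k)\le\alpha(2k^2)\le Ck^{2\beta}$. For $\beta<\kappa/12$ this is a contradiction, and Claim~\ref{claim:diam} is proved.

\medskip
Finally let $z\in M$ and $k:=u(z)\le C'd(z)$. The points for which $k$ is not large form a compact set, and there the proposition is clear. Otherwise $S_k\subset B(z,2\sqrt k)$. If a bounded set $E$ contains this ball, then $E\cup\{u<k+\frac12\}$ contains $B(x_0,1)$ and has perimeter at most $\Per E$. Thus $\alpha(z,2\sqrt k)\ge\alpha(1)$.
\end{proof}

\begin{corol}\label{cor:scales}
Without any assumption on volume growth, there are arbitrarily large $D$ such that
$$\alpha(z,D^{1-\eta/2})\ge\min\{\alpha(1),1/24\}\quad\text{for all }z\in B(x_0,D).$$
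\end{corol}

\begin{proof}
If $\alpha(D)>D^\eta$, then $\alpha(z,2D)>D^\eta$ for these $z$, and \eqref{eq:alpha} gives the lower bound $1/24$. If there are no arbitrarily large $D$ of this kind, then Proposition~\ref{prop:slow} applies.
\end{proof}

\section{A persistence theorem}\label{sec:persist}

\begin{theo}\label{thm:persist}
Let $g(\cdot)$ and $\tilde g(\cdot)$ be complete Ricci flows with $\Ric\ge0$ on a $3$-manifold, defined on $[0,T]$ with $T\le1$, and such that $g(0)=\tilde g(0)$. Suppose that for some $\theta\in(0,2)$, some $x_0$, and arbitrarily large $D$, both flows satisfy
$$|\Rm|\le D^{2-\theta}/t\quad\text{on }B_0(x_0,D)\times(0,T].$$
Then the two flows are equal.
\end{theo}

\begin{proof}
We use Kotschwar's energy on a region whose boundary recedes quickly. The energy controls the difference of the flows at points well inside the region. A point near the boundary was well inside a short time earlier, and this allows a continuity argument.

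\paragraph{Step 1: the setting.}
Let $D$ be large, and put $Q:=D^{2-\theta}$ and $\mu(t):=Q/t$. By the shrinking balls lemma \cite[Corollary 3.3]{ST2}, the bound $|\Rm|\le Q/t$ on $B_0(x,\rho)$ implies $B_t(x,\rho-C\sqrt{Qt})\subset B_0(x,\rho)$. Hence $B_t(x,D/3)\subset B_0(x,D/2)$ for all $x\in B_0(x_0,D/2)$ and for both flows. Shi's estimates \cite{Shi} then give, for both flows, $|\nabla^j\Rm|\le C\mu^{1+j/2}$ on $B_0(x_0,D/2)$ for $j\le2$. Define
$$w(x,t):=\sqrt\mu\,\Big(\frac D4-\frac D8\,t^{1/4}-d_T(x_0,x)\Big),\qquad P_t:=\{w(\cdot,t)\ge0\}.$$
The sets $P_t$ are compact, decrease with $t$, and lie in $B_0(x_0,D/2)$. On $P_t$ we have
\begin{equation}\label{eq:w}
|\nabla w|\le\sqrt\mu,\qquad\partial_tw\le-\Lambda(t)\mu,\qquad\text{where }\Lambda(t):=\tfrac1{32}D^{\theta/2}t^{-1/4}.
\end{equation}

We view curvature tensors as $(3,1)$-tensors, take norms with respect to $g(t)$, and put
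$$h:=g-\tilde g,\quad\Gamma:=\nabla-\tilde\nabla,\quad S:=\Rm-\widetilde\Rm,\quad S_1:=\nabla\Rm-\tilde\nabla\widetilde\Rm,$$
$$f:=|h|+\mu^{-1/2}|\Gamma|,\qquad F:=\mu^{-1}|S|+\mu^{-3/2}|S_1|.$$
The equation determines all time derivatives of a flow at $t=0$. So these quantities vanish to infinite order as $t\to0$, uniformly on compact sets. At points of $P_t$ where $|h|\le\frac12$, the computations of \cite{Kot} give a tensor $U$ such that
\begin{equation}\label{eq:kot}
\begin{gathered}
|\partial_th|\le C|S|,\qquad|\partial_t\Gamma|\le C(|S_1|+\mu^{3/2}|h|),\qquad|S_1|\le|\nabla S|+C\mu|\Gamma|,\\
|\partial_tS-\Delta S-\dive U|\le C(\mu|S|+\mu^2f),\qquad|U|\le C\mu^{3/2}f.
\end{gathered}
\end{equation}

Assume that $f\le\frac12$ on $P_t$ for all $t\le t_1$. This holds if $t_1$ is small. We shall show that, for $D$ large independently of $t_1$, it implies $f\le\frac14$ on $P_{t_1}$. It will follow that we may take $t_1=T$.

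\paragraph{Step 2: the energy.}
Let $\phi$ be $w$ truncated to take values in $[0,1]$, and put
$$q:=|h|^2+\mu^{-1}|\Gamma|^2+\mu^{-2}|S|^2.$$
Then $q\le C$ on $P_t$, and $\partial_t\phi\le0$. For a large universal constant $C_3$ and $N\ge1$, put
$$w_N:=\min\{w,\,N-C_3Q\log t\},\qquad\mathcal E_N:=\int\phi^2e^{w_N}q\,d\vol_t.$$
For large $D$ we have $\partial_tw_N\le-C_3\mu$ on $P_t$. By the infinite order vanishing, $\mathcal E_N\to0$ as $t\to0$. We differentiate $\mathcal E_N$ using \eqref{eq:kot}, and integrate the terms $\Delta S$ and $\dive U$ by parts. This gives
$$\mathcal E_N'+\mu^{-2}\!\int\phi^2e^{w_N}|\nabla S|^2\le\int\phi^2e^{w_N}(C\mu+\partial_tw_N)\,q+C\mu\int_{\{0<w<1\}}q\le-\mu\mathcal E_N+C\mu D^3.$$
Multiply by $t$, integrate in time using $t\mu=Q\ge1$, and let $N\to\infty$. We find that $\int\phi^2e^wq\le CQD^3$ and $\int_0^{t_1}\!\int\phi^2e^w\mu^{-3}|\nabla S|^2\le CD^3$. Consequently $Y(t):=\int\phi^2e^wF^2\,d\vol_t$ satisfies
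\begin{equation}\label{eq:Y}
\int_0^{t_1}Y\,dt\le CD^5.
\end{equation}

\paragraph{Step 3: pointwise bounds.}
Since $|\Gamma|\le\sqrt\mu$, Shi's estimates give $F\le C$ and $|\nabla F|\le C\sqrt\mu$ on $P_t$. If $w(x,t)\ge2$, then on the ball of radius $cF(x,t)/\sqrt\mu$ around $x$ we have $F\ge F(x,t)/2$ and $w\ge w(x,t)-1\ge1$. Also $\vol B_t(x,\rho)\ge(\rho/D)^3\vol B_t(x_0,1)$ for $\rho\le1$. Therefore
\begin{equation}\label{eq:F}
F(x,t)^5\le C'D^3\mu^{3/2}e^{-w(x,t)}Y(t),
\end{equation}
where $C'$ does not depend on $D$.

Fix $x\in P_{t_1}$ and put $t_*:=(1-c_1/Q)t_1$, where $c_1>0$ is small and universal. By \eqref{eq:kot} we have $\partial_tf\le C_4\mu(f+F)$ at $x$, with $C_4$ universal. By \eqref{eq:w} we have $w(x,t)\ge\int_t^{t_1}\Lambda\mu$. For large $D$ and $t\le t_*$, this implies
$$w(x,t)\ge10C_4\int_t^{t_1}\mu\qquad\text{and}\qquad w(x,t)\ge\frac{c_1}2\Lambda(t)\ge2.$$
We integrate the differential inequality from time $0$. There is no initial term, again by the infinite order vanishing. Using \eqref{eq:F}, we get
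\begin{equation}\label{eq:small}
\sup_{t\le t_*}f(x,t)\le C'\int_0^{t_*}\mu\,(D^3\mu^{3/2}Y)^{1/5}\,e^{-c_1\Lambda(t)/20}\,dt.
\end{equation}
The exponential beats all powers of $D$ and $1/t$. So by \eqref{eq:Y} and H\"older's inequality, the right-hand side tends to $0$ as $D\to\infty$, uniformly in $x$ and $t_1$. On $[t_*,t_1]$ we have $\partial_tf\le C\mu$, so $f$ increases there by at most $Cc_1\le\frac18$. Thus $f\le\frac14$ on $P_{t_1}$, as required.

\medskip
We can now take $t_1=T$. Given $x$ and $t<T$, we have $x\in P_T$ and $t\le t_*$ for all large $D$. Letting $D\to\infty$ in \eqref{eq:small} gives $h(x,t)=0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Reduction to $\Rr^3$}

By Chen, Xu and Zhang \cite{CXZ}, nonnegative Ricci curvature is preserved by every complete $3$-dimensional Ricci flow, whether or not its curvature is bounded. So both flows have $\Ric\ge0$ at all times. The set of times up to which they agree is closed. It is therefore enough to show that they agree for a short time.

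We lift both flows to the universal cover, which we call $M$. If $M$ is compact, Hamilton's theorem applies. Otherwise, by G.~Liu \cite{Liu}, either $M$ is diffeomorphic to $\Rr^3$ or $(M,g(0))$ splits off a line. So if $M$ is not diffeomorphic to $\Rr^3$, then $g(0)$ is a product metric on $S^2\times\Rr$. It has bounded nonnegative sectional curvature, and Chen's theorem \cite{Che} applies. From now on $M$ is diffeomorphic to $\Rr^3$.

\subsection{The curvature bound}

Fix $x_0\in M$. By \eqref{eq:alpha}, there is $A_*>0$ such that $\alpha_t(x_0,1)\ge A_*$ for all $t\in[0,T]$ and for both flows. Put
$$L:=\min\{c_0A_*,1/24\},\qquad T_1:=\min\{T,L/60\}.$$
Let $D\ge1$ be one of the numbers given by Corollary~\ref{cor:scales} for the metric $g(0)$, and put $r:=D^{1-\eta/2}$. Let $z\in B_0(x_0,D)$. Then $\alpha_0(z,r)\ge L$. We apply Lemma~\ref{lem:compare} with $K=\{z\}$ and $s=\sigma=r$. For either flow it gives
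$$\alpha_t(z,2r)\ge L-(8\pi+1)t\ge L/2\quad\text{for }t\le T_1.$$
By \eqref{eq:alpha}, this means that $\vol B_t(z,2r)\ge v(2r)^3$ with $v:=L/(24r^2)$. Moreover $T_1\le L/6=v(2r)^2$. Theorem~\ref{thm:curv} with $\epsi=\eta/8$ now yields, for $0<t\le T_1$ and $D$ large,
$$|\Rm|(z,t)\le\frac{C'D^{(2-\eta)(1+\eta/8)}}t\le\frac{D^{2-\eta/2}}t.$$
This holds for both flows and for arbitrarily large $D$, and $T_1$ does not depend on $D$. By Theorem~\ref{thm:persist}, the flows agree on $[0,T_1]$. This proves Theorem~\ref{thm:main}.\qed

\end{document}
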